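\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[unicode]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\q}[1]{\mathcal{#1}}
\newcommand{\e}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{nb}{Remark}
\allowdisplaybreaks

\begin{document}

\title[Resolution of singularities for wave maps in three dimensions]{Resolution of non-oscillating singularities for corotational wave maps in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35L05, 35L71, 35B44}
\keywords{wave maps, supercritical, self-similar blow up, harmonic map, Liouville theorem}

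\begin{abstract}
We study singularities of smooth corotational wave maps from $\R^{1+3}$ to $\Sp^3$, an energy supercritical problem, with no assumption on the size of the data or on the blow up rate. We prove that if the solution has a limit along the backward light cone, then either it converges in $\q C^1$ to a single self-similar solution, or it resolves into exactly one harmonic map along a sequence of times. Any other singularity crosses the equator or the poles infinitely often on the cone. As a consequence, every singularity whose angle stays in $[0,\pi/2]$ has the profile of Shatah, Turok and Spergel.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main results}

A wave map $U:\R^{1+d}\to\Sp^d\subset\R^{d+1}$ is a solution of
\[ \partial_{tt}U-\Delta U=(|\nabla U|^2-|\partial_tU|^2)U. \]
It is corotational if $U(t,x)=(\sin\psi(t,r)\,x/r,\cos\psi(t,r))$, where $r=|x|$. In dimension $d=3$, the angle $\psi$ solves
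\begin{equation}\label{wm}\tag{WM}
\partial_{tt}\psi-\partial_{rr}\psi-\frac2r\partial_r\psi+\frac{\sin 2\psi}{r^2}=0 .
\end{equation}
We call $\psi$ smooth if it extends to a smooth odd function of $r$. In particular $\psi(t,0)=0$. The poles and the equator of the sphere correspond to the sets
\[ \q V:=\pi\Z,\qquad \q E:=\pi/2+\pi\Z . \]

For $d=2$, singularities of arbitrary size are well understood. Struwe \cite{Str03} showed that they produce a harmonic map. C\^ote \cite{Cote} proved that, along a sequence of times, the solution in the backward light cone is asymptotically a sum of harmonic maps (see also Jia and Kenig \cite{JK}). Duyckaerts, Kenig, Martel and Merle \cite{DKMM} and Jendrej and Lawrie \cite{JL} then obtained this decomposition for all times. These works use the scale invariance of the energy in an essential way.

For $d=3$ the energy scales like a length, and gives no bound on rescalings near a singularity. Two kinds of objects may describe blow up. The first are the self-similar solutions $f(r/(T-t))$. We call \emph{profile} a function $f\in\q C^1([0,1])\cap\q C^2((0,1))$ such that
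\begin{equation}\label{eq:profile}
(\rho^2f')'=\frac{\sin 2f}{1-\rho^2},\qquad f(0)=0,\quad f(1)=\frac\pi2 .
\end{equation}
Shatah \cite{Sha} constructed a profile, and Turok and Spergel \cite{TS} found the formula $f_0(\rho)=2\arctan\rho$. Bizo\'n \cite{Biz} constructed infinitely many. The second kind are the rescalings of the harmonic map $Q$, defined by
\[ (r^2Q')'=\sin 2Q,\qquad Q(0)=0,\quad Q'(0)=1 . \]
It has infinite energy, and tends to $\pi/2$ at infinity while oscillating around this value.

Numerical simulations led Bizo\'n, Chmaj and Tabor \cite{BCT} to suggest that blow up for \eqref{wm} is always self-similar, and is generically given by $f_0$. The stability of $f_0$ is now known \cite{Don,DSA,CDX}, even without symmetry \cite{DM}. For general large solutions, Dodson and Lawrie \cite{DL} proved that the critical Sobolev norm cannot stay bounded at a singularity. These results do not identify the shape of a singularity far from $f_0$.

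Our aim is to describe such singularities. Let $\psi$ be a smooth solution in the cone
\[ \Gamma:=\{(t,r)\mid 0\le t<T,\ 0\le r\le T-t\}. \]
We say that $\psi$ is \emph{singular} if $\nabla_{t,r}\psi$ is unbounded on $\Gamma$. By standard continuation arguments, this happens whenever a smooth solution of the Cauchy problem has finite maximal time $T$. Define the \emph{trace} of $\psi$ on the light cone by
\[ q(t):=\psi(t,T-t). \]

\begin{thm}\label{th1}
Let $\psi$ be a smooth singular solution of \eqref{wm} on $\Gamma$. Then exactly one of the following holds.
\begin{enumerate}
\item (Self-similar blow up) There exist a profile $f$ and $\iota\in\{-1,1\}$ such that, as $t\uparrow T$,
\begin{align*}
\psi(t,(T-t)\rho)&\to\iota f(\rho)&&\text{in }\q C^1([0,1]),\\
(T-t)(\partial_t\psi)(t,(T-t)\rho)&\to\iota\rho f'(\rho)&&\text{in }\q C([0,1]).
\end{align*}
\item (One harmonic map) There exist $\iota\in\{-1,1\}$, times $t_n\uparrow T$ and scales $0<\lambda_n\ll T-t_n$ such that
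\[ \sup_{0\le r\le T-t_n}\big|\psi(t_n,r)-\iota Q(r/\lambda_n)\big|\to0 . \]
Moreover, as $t\uparrow T$, $\psi(t,(T-t)\rho)\to\iota\pi/2$ locally uniformly in $\rho\in(0,1]$, and $(T-t)\|\partial_r\psi(t)\|_{L^\infty(r\le T-t)}\to+\infty$.
\item (Oscillation) The trace $q$ has no limit at $T$. In this case $\sin 2q$ takes both signs in every neighborhood of $T$, and the oscillation of $q$ on $[T-2\tau,T-\tau]$ does not tend to $0$ as $\tau\to0$.
\end{enumerate}
\end{thm}

\begin{nb}
Thus the convergence of one scalar function is necessary and sufficient for the resolution (1) or (2) to hold. It suffices for instance that $q$ meet $\q V\cup\q E$ only finitely many times. We assume no scale invariant bound. In case (1), the type I estimate $|\nabla_{t,r}\psi|\le C/(T-t)$ is part of the conclusion.
\end{nb}

\begin{nb}
Theorem \ref{th1} stops short of a complete classification. We are not able to exclude case (3), which would contain any discretely self-similar solution that is not self-similar. Such solutions exist for other supercritical wave equations \cite{CIP}. In case (2), we identify the harmonic map only along a sequence of times, as in \cite{Cote}, and we do not discuss whether this case occurs. For $d\ge7$, solutions concentrating a harmonic map were constructed in \cite{GIN}.
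\end{nb}

Results of this kind for large solutions are usually derived from a Lyapunov functional in self-similar variables. This is so in the work of Matano and Merle \cite{MM} on the supercritical heat equation, and of Merle and Zaag \cite{MZ} on the one dimensional wave equation. We know of no such functional for \eqref{wm}: the natural candidate carries the weight $(1-\rho^2)^{-1}$, and is in general infinite.

\subsection{Outline of the proof}

There are two difficulties. First, nothing bounds the rescaled solutions a priori. Second, even if they converge for $r>0$, an arbitrary structure could persist near the axis, at scales much smaller than $T-t$. It would carry a vanishing share of the energy, so no quantization argument can detect it.

We deal with the first difficulty in Section 2. Following Christodoulou \cite{Chr}, we write the equation on outgoing light cones as a transport equation. As the nonlinearity is both bounded and Lipschitz, comparing two incoming rays yields an inequality of the form $M\le C+2\ln(1+M)$ for $M=\sup r|(\partial_t+\partial_r)\psi|$. Hence every smooth solution satisfies
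\[ r\,|(\partial_t+\partial_r)\psi|\le 8\quad\text{near the vertex of }\Gamma . \]

Section 3 is the core of the paper. We prove that an eternal solution which obeys these bounds, and stays close to a pole or to the equator for $r\ge1$, is stationary. The principle is that of Duyckaerts, Kenig and Merle \cite{DKM}: a solution which does not radiate cannot move. Near the equator, however, the energy is infinite and the linearized operator is not bounded from below. We use instead the positivity of the outgoing flux, which controls an $\dot H^{1/2}$ norm in time, and the fact that cut-off functions can be made small in $\dot H^{1/2}(\R)$.

Section 4 applies these Liouville theorems near the axis. Section 5 shows that a blow up limit with constant trace is self-similar. In Section 6 we prove Theorem \ref{th1}, together with the following result. It is a supercritical counterpart, under a sign condition, of the $L^\infty$ threshold theorem \cite[Theorem 1.2]{Cote}.

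\begin{thm}\label{th2}
There exists $\delta_0>0$ such that the following holds for every smooth solution $\psi$ of \eqref{wm} on $\Gamma$.
\begin{enumerate}
\item If $\operatorname{dist}(q,\q V)\le\delta_0$ near $T$, or if $0\le q\le c<\pi/2$ near $T$, then $\psi$ is not singular.
\item If $0\le\psi\le\pi/2$ on $\Gamma$ and $\psi$ is singular, then case (1) of Theorem \ref{th1} holds, with $\iota f(\rho)=2\arctan\rho$.
\end{enumerate}
\end{thm}

\section{Preliminaries}

\subsection{Retarded coordinates}

Set $\phi(u,r):=\psi(T+u+r,r)$. From now on, $\partial_r$ is taken at fixed $u$ unless otherwise stated. Let
\[ \q K:=\{(u,r)\mid u<0,\ 0<r\le|u|/2\},\qquad \q K_a:=\q K\cap\{u\ge a\},\qquad \q H:=\R\times(0,\infty). \]
The function $\phi$ is defined on $\q K_{-T}$ and is smooth up to $r=0$. The light cone is the line $r=|u|/2$. We use throughout the notation
\[ h:=\partial_r(r\phi),\qquad\theta:=r\partial_r\phi=h-\phi . \]
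Then \eqref{wm} becomes
\begin{equation}\label{eq:h}
(\partial_r-2\partial_u)h=\frac{\sin2\phi}{r},\qquad \phi(u,r)=\frac1r\int_0^rh(u,\rho)\,d\rho .
\end{equation}
We call \emph{ray} a characteristic $\sigma\mapsto(u-2\sigma,r+\sigma)$. For $\sigma\ge0$ it goes to the past and remains in $\q K$. The light cone is itself a ray.

Multiplying \eqref{eq:h} by $r\partial_u\phi$ and integrating in $r$ gives the energy identity
\begin{equation}\label{eq:energy}
\partial_uE=\theta\,r\partial_u\phi-(r\partial_u\phi)^2,\qquad E(u,r):=\int_0^r\Big(\frac{\theta^2}2+\sin^2\phi\Big)d\rho .
\end{equation}
Near a pole it is convenient to use $g:=\partial_rh+2h/r=r^{-1}\partial_{rr}(r^2\phi)$, whose equation has no linear source. Indeed, \eqref{eq:h} gives
\begin{gather}
(\partial_r-2\partial_u)g=-\frac{S}{r^2},\qquad S:=2\phi-\sin2\phi+4\theta\sin^2\phi,\label{eq:g}\\
\phi=\frac1{r^2}\int_0^r(r-\rho)\rho\,g\,d\rho,\qquad h=\frac1{r^2}\int_0^r\rho^2g\,d\rho .\label{eq:ginv}
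\end{gather}

\subsection{A universal bound}

\begin{prop}\label{prop:bound}
Let $\psi$ be a smooth solution on $\Gamma$. There exists $a<0$ such that $|\theta|\le8$ and $r|\partial_rh|\le18$ on $\q K_a$.
\end{prop}

\begin{proof}
Fix $-T\le u_0\le u<0$. Let $C_0=\sup|\partial_rh(u_0,\cdot)|$, and let $M$ be the supremum of $|\theta|$ over the retarded times in $[u_0,u]$. Both are finite. With $\sigma_0=(u-u_0)/2$,
\begin{equation}\label{eq:ray}
h(u,r)=h(u_0,r+\sigma_0)-\int_0^{\sigma_0}\frac{\sin2\phi(u-2\sigma,r+\sigma)}{r+\sigma}\,d\sigma .
\end{equation}
For $0<r'<r$ we have $\ln\frac{r+\sigma}{r'+\sigma}\le r/\sigma$, so that
\[ |\sin2\phi(u-2\sigma,r+\sigma)-\sin2\phi(u-2\sigma,r'+\sigma)|\le2\min(1,Mr/\sigma). \]
It follows that
\begin{align*}
|h(u,r)-h(u,r')|&\le C_0r+\int_0^\infty\Big(\frac1{r'+\sigma}-\frac1{r+\sigma}\Big)d\sigma+2\int_0^\infty\frac{\min(1,Mr/\sigma)}{r+\sigma}\,d\sigma\\
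&\le C_0r+\ln(r/r')+2+2\ln(1+M).
\end{align*}
Now $\theta(u,r)$ is the mean of $h(u,r)-h(u,r')$ over $r'\in(0,r)$. Hence
\begin{equation}\label{eq:log}
|\theta(u,r)|\le C_0r+3+2\ln(1+M).
\end{equation}
With $u_0=-T$, this yields $M\le C_0T+3+2\ln(1+M)$, so $\theta$ is bounded on $\q K_{-T}$. Let $M_*=\limsup_{u\to0}\sup_r|\theta(u,r)|$. Letting $u\to0$ and then $u_0\to0$ in \eqref{eq:log}, we get $M_*\le3+2\ln(1+M_*)$. Thus $M_*<8$.

Finally, choose $u_0$ such that $|\theta|\le8$ on $\q K_{u_0}$. There $|\partial_r(\sin2\phi/r)|\le17/r^2$. Differentiating \eqref{eq:ray} gives $r|\partial_rh|\le C_0r+17$.
\end{proof}

\subsection{Tame solutions}

Let $D$ be one of $\q K$, $\q K_a$, $\q H$, or a rectangle $I\times(0,R]$. We say that $\phi$ is a \emph{tame solution} on $D$ if:
\begin{enumerate}
\item[(T1)] $\phi$ and $\partial_r\phi$ are continuous, and the transport equation in \eqref{eq:h} holds along every ray;
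\item[(T2)] $|\theta|\le8$ and $|h(u,r)-h(u,r')|\le18|\ln(r/r')|$;
\item[(T3)] whenever $[u_1,u_2]\times\{r\}\subset D$, we have $\phi(\cdot,r)\in H^1(u_1,u_2)$ and
\[ E(u_2,r)+\int_{u_1}^{u_2}\big((r\partial_u\phi)^2-\theta\,r\partial_u\phi\big)du\le E(u_1,r). \]
\end{enumerate}
No condition is imposed at $r=0$. The class is invariant under scaling, translation in $u$, and addition of an element of $\q V$. By Proposition \ref{prop:bound} and \eqref{eq:energy}, a smooth solution on $\Gamma$ is tame on some $\q K_a$.

For a tame solution, $|S|\le C\phi^2$ and $|\nabla h|\le C/r$. Also $0\le E\le33r$, so that (T3) implies
\begin{equation}\label{eq:flux}
\int_{u_1}^{u_2}(r\partial_u\phi)^2du\le 66(r+u_2-u_1).
\end{equation}

\begin{lem}\label{lem:compact}
Let $\phi_n$ be tame solutions on domains which exhaust $D$, and assume that they are bounded at one point. Then, up to a subsequence, $(\phi_n,h_n,E_n)\to(\phi,h,E)$ locally uniformly on $D$, where $\phi$ is a tame solution.
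\end{lem}

\begin{proof}
The $h_n$ are locally uniformly Lipschitz. The $\phi_n$ are locally equicontinuous by (T2) and \eqref{eq:flux}. We apply Ascoli's theorem. The $E_n$ converge because their integrands are uniformly bounded. Properties (T1) and (T2) pass to the limit, and so does (T3), by weak lower semicontinuity in $L^2(u_1,u_2)$.
\end{proof}

Let now $\phi$ be tame on $\q H$. By (T2), the difference of the values of $h$ on two rays tends to $0$ as $\sigma\to\infty$. Subtracting the transport equations on two rays, we infer that $h\in\q C^1(\q H)$ and
\begin{equation}\label{eq:hr}
\partial_rh(u,r)=-\int_0^\infty\partial_r\Big(\frac{\sin2\phi}r\Big)(u-2\sigma,r+\sigma)\,d\sigma .
\end{equation}
As $h$ grows at most logarithmically along a ray, we can also integrate the derivative of $2h/r$ along it. Adding the two formulas gives
\begin{equation}\label{eq:gint}
g(u,r)=\int_0^\infty\frac{S(u-2\sigma,r+\sigma)}{(r+\sigma)^2}\,d\sigma .
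\end{equation}
Formulas \eqref{eq:ginv} remain valid, because $\phi$, $h$ and $rg$ are $O(|\ln r|)$ as $r\to0$.

\begin{lem}[Uniqueness from infinity]\label{lem:unique}
Let $\phi,\tilde\phi$ be tame on $\q H$. Assume that $|\phi-\tilde\phi|+|h-\tilde h|\le Cr^{-3}$ for all $u\in\R$ and $r\ge1$. Then $\phi=\tilde\phi$.
\end{lem}

\begin{proof}
Let $N(r)=\sup_ur|\phi-\tilde\phi|$, which is locally bounded on $(0,\infty)$ by (T2). Integration along rays gives $|h-\tilde h|(u,r)\le2\int_r^\infty N(\rho)\rho^{-2}d\rho$. We integrate in $r$ from infinity:
\[ N(r)\le2\int_r^\infty(\rho-r)N(\rho)\frac{d\rho}{\rho^2}. \]
Hence $\sup_{r\ge1}r^2N\le\frac13\sup_{r\ge1}r^2N$, and $N=0$ on $[1,\infty)$. By Gronwall's lemma, $N=0$ on $(0,1]$ as well.
\end{proof}

\subsection{Stationary and self-similar solutions}

A function $\phi=F(r)$ solves \eqref{eq:h} if and only if $(r^2F')'=\sin2F$. A function $\phi=F(2r/|u|)$ does if and only if
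\begin{equation}\label{eq:ode}
(x^2F')'=\frac{\sin2F}{1-x},\qquad0<x<1 .
\end{equation}
This is the equation in \eqref{eq:profile}, in the variable $x=2\rho/(1+\rho)$.

\begin{lem}\label{lem:ode}
\begin{enumerate}
\item A stationary solution on $(0,\infty)$ with $rF'$ bounded is either a constant of $\q V\cup\q E$, or equal to $m\pm Q(\cdot/\lambda)$ for some $m\in\q V$ and $\lambda>0$.
\item Let $F\in\q C^1((0,1])$ be a non constant solution of \eqref{eq:ode}, with $xF'$ bounded and $F(1)\in\q V\cup\q E$. Then $F$ has a limit $m\in\q V$ at $0$, and $F(1)=m\pm\pi/2$.
\item For $\ell\in\q E$ and $p\in\R$, equation \eqref{eq:ode} has a unique solution $F_p\in\q C^1((0,1])$ with $F_p(1)=\ell$ and $F_p'(1)=p$. The set $\q P$ of all $p$ such that $xF_p'$ is bounded is countable.
\item The only profile with values in $[0,\pi/2]$ is $2\arctan\rho$.
\end{enumerate}
\end{lem}

The proof is given in the Appendix.

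\section{Two Liouville theorems}

In what follows $\e_0\in(0,1)$ is a sufficiently small absolute constant.

\subsection{Near a pole}

\begin{prop}\label{prop:pole}
Let $\ell\in\q V$, and let $\phi$ be tame on $\q H$, with $|\phi-\ell|\le\e_0$ for $r\ge1$. Then $\phi\equiv\ell$.
\end{prop}

\begin{proof}
We may assume $\ell=0$.

\medskip
\emph{Step 1: Expansion at infinity.} Let $M(r)=\sup\{|\phi(u,\rho)|\mid u\in\R,\ \rho\ge r\}$. By \eqref{eq:gint}, $r|g|\le CM(r)^2$ for $r\ge1$. By (T2), $r|g|\le C(1+|\ln r|)$ for $r\le1$. So \eqref{eq:ginv} gives, for $r\ge1$,
\begin{equation}\label{eq:M}
|\phi(u,r)|+|h(u,r)|\le\frac Cr\Big(1+\int_1^rM(\rho)^2d\rho\Big).
\end{equation}
The right-hand side is non-increasing in $r$, because $M$ is non-increasing and $M(1)\le1$. Therefore $rM(r)\le C+C\e_0\int_1^rM$. Gronwall's lemma gives $M(r)\le Cr^{-3/4}$ if $\e_0$ is small. Going back to \eqref{eq:M}, we see that $\phi$, $h$ and $\theta$ are $O(1/r)$. Then $S=O(r^{-3})$ and $g=O(r^{-4})$. Consequently
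\[ A(u):=\int_0^\infty\rho\,g\,d\rho\quad\text{and}\quad B(u):=\int_0^\infty\rho^2g\,d\rho \]
are bounded and continuous, and uniformly in $u$,
\begin{equation}\label{eq:exp}
\phi=\frac{A}r-\frac B{r^2}+O(r^{-3}),\qquad h=\frac B{r^2}+O(r^{-3}),\qquad\partial_rh=O(r^{-3}).
\end{equation}
We integrate \eqref{eq:h} in $u$, multiply by $r^2$ and let $r\to\infty$. This gives $B'=-A$.

\medskip
\emph{Step 2: The limit $u\to-\infty$.} The energy $E(u,\infty)$ is bounded. Letting $r\to\infty$ in (T3) and using the Cauchy--Schwarz inequality, we obtain for $u_1<u_2$
\begin{equation}\label{eq:bondi}
\frac{(A(u_2)-A(u_1))^2}{2(u_2-u_1)}\le E(u_1,\infty)-E(u_2,\infty).
\end{equation}
In particular $E(\cdot,\infty)$ is non-increasing, and has a finite limit at $-\infty$.

Choose $u_n\to-\infty$ such that $\phi(u_n+\cdot,\cdot)$ converges to a tame solution $\phi^*$. Step 1 applies to $\phi^*$, and $A(u_n+\cdot)\to A^*$ by \eqref{eq:exp}. By \eqref{eq:bondi}, $A^*$ is constant. As $B^*$ is bounded and has derivative $-A^*$, we get that $A^*=0$ and $B^*$ is constant. By \eqref{eq:exp} and Lemma \ref{lem:unique}, $\phi^*$ coincides with all its translates in $u$. So it is stationary and tends to $0$ at infinity, and Lemma \ref{lem:ode}(1) shows that $\phi^*=0$.

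By dominated convergence, $E(u_n,\infty)\to0$. Since $E(\cdot,\infty)$ is non-negative and non-increasing, it vanishes identically.
\end{proof}

\subsection{Near the equator}

Around the equator, the linearized operator acting on $r\phi$ is
\[ \q L:=\partial_{rr}-2\partial_{ur}+2/r^2 . \]
Its stationary solutions are $r^{1/2\pm i\gamma}$, where $\gamma=\sqrt7/2$. Let $J$ be the solution of
\[ J''-2iJ'+2s^{-2}J=0\quad\text{on }(0,\infty),\qquad (J,J')\to(1,0)\quad\text{as }s\to\infty. \]
It is a multiple of $e^{is}\sqrt s\,H^{(2)}_{i\gamma}(s)$. We set $J(-s)=\overline{J(s)}$, which gives a solution of the same equation for $s<0$. Differentiation shows that
\begin{equation}\label{eq:wronskian}
|J|^2-\operatorname{Im}(J'\bar J)=1 .
\end{equation}
In particular $J$ does not vanish. As $s\to0^+$, $J(s)=\sqrt s(\alpha s^{i\gamma}+\beta s^{-i\gamma})+O(s^{3/2})$, and \eqref{eq:wronskian} forces $\gamma(|\beta|^2-|\alpha|^2)=1$. Hence
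\begin{equation}\label{eq:J}
|J(s)|^2\simeq\min(|s|,1).
\end{equation}
Below, $\hat w(\omega,r)$ is the unitary Fourier transform in $u$, and all Sobolev norms are taken in $u$ at fixed $r$. We use the seminorm $\|w\|_{\dot H^{1/2}}^2=\iint|w(u)-w(u')|^2|u-u'|^{-2}dudu'$. Define
\begin{align*}
X[w](r)&:=\Big\|\frac{\omega\,\hat w(\omega,r)}{J(\omega r)}\Big\|_{L^2_\omega}\simeq\|\partial_uw(r)\|_{L^2}+r^{-1/2}\|w(r)\|_{\dot H^{1/2}},\\
\q B[\Sigma](\omega,r)&:=\int_r^\infty e^{-2i\omega\rho}J(\omega\rho)\hat\Sigma(\omega,\rho)\,d\rho .
\end{align*}

\begin{lem}[Positivity of the flux]\label{lem:flux}
Let $w$ be real and continuous on $\R\times[1,\infty)$, and supported in a bounded range of $u$. Assume that $w(\cdot,r)\in H^1$, that $\partial_rw$ is of class $\q C^1$, and that $\partial_rw=0$ for large $r$. Let
\[ \Phi[w](r):=\int_\R\big((\partial_uw)^2-\partial_uw\,\partial_rw\big)du . \]
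Then $X[w](r)\le\max(\Phi[w](r),0)^{1/2}+\|\q B[\q Lw](r)\|_{L^2_\omega}$.
\end{lem}

\begin{proof}
Fix $\omega\ne0$. Write $j(r)=J(\omega r)$ and $\q B=\q B[\q Lw]$, and denote $\partial_r$ by a prime. The function $e^{-2i\omega r}(j\hat w'-j'\hat w)$ tends to $0$ at infinity, and its derivative is $e^{-2i\omega r}j\,\widehat{\q Lw}$. Hence
\[ \hat w'=(j'/j)\hat w-e^{2i\omega r}\q B/j . \]
By \eqref{eq:wronskian}, $\operatorname{Im}(j'/j)=\omega(1-|j|^{-2})$. Plancherel's formula now gives
\[ \Phi[w]=\int\big(\omega^2|\hat w|^2-\omega\operatorname{Im}(\hat w'\,\overline{\hat w})\big)d\omega\ge X[w]^2-X[w]\,\|\q B\|_{L^2_\omega}, \]
and the result follows.
\end{proof}

\begin{prop}\label{prop:equator}
Let $\ell\in\q E$, and let $\phi$ be tame on $\q H$, with $|\phi-\ell|\le\e_0$ for $r\ge1$. Then $\phi$ does not depend on $u$.
\end{prop}

\begin{proof}
Let $\eta=\phi-\ell$, $v=r\eta$ and $k=\partial_rv=h-\ell$. Then
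\[ (\partial_r-2\partial_u)k=-\frac{\sin2\eta}r,\qquad\text{that is}\qquad\q Lv=\frac Nr,\quad N:=2\eta-\sin2\eta=O(\eta^3). \]

\emph{Step 1: Decay.} We show that for $r\ge1$,
\begin{equation}\label{eq:decay}
|\eta|+|\theta|+|k|+r|\partial_rk|+r|\partial_uk|\le Cr^{-1/2}.
\end{equation}
Let $\kappa(r)$ be smooth, with $\kappa=0$ for $r\le1$ and $\kappa=1$ for $r\ge2$. Then
\[ \q L(\kappa v)=\Sigma:=\kappa N/r+2\kappa'(k-\partial_uv)+\kappa''v . \]
In the coordinates $(t,r)=(u+r,r)$ we have $\q L=\partial_{rr}-\partial_{tt}+2/r^2$, and we regard $r$ as the evolution variable. Riemann's representation formula reads
\[ (\kappa v)(t,r)=\frac12\int_1^r\int_{|s|<r-\rho}P\Big(\frac{r^2+\rho^2-s^2}{2r\rho}\Big)\Sigma(t+s,\rho)\,ds\,d\rho . \]
Here $P=P_{-1/2+i\gamma}$ is the Legendre function, which solves $(z^2-1)P''+2zP'+2P=0$ with $P(1)=1$. As $|P(z)|\le Cz^{-1/2}$ for $z\ge1$, the kernel is bounded by
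\[ C\sqrt{r\rho}\,(r^2+\rho^2-s^2)^{-1/2}. \]
On $|s|<r-\rho$, this majorant is bounded, increases with $|s|$, and has integral at most $C\sqrt{r\rho}$. The last two terms of $\Sigma$ are supported in $1\le\rho\le2$. By \eqref{eq:flux}, they are uniformly bounded in $L^1$ on time intervals of unit length. So they contribute $O(\sqrt r)$. With $y(r)=\sqrt r\,\|\eta(r)\|_{L^\infty}$, we obtain
\[ y(r)\le C+C\int_1^r\|\eta(\rho)\|_{L^\infty}^2\,y(\rho)\frac{d\rho}\rho . \]
By Gronwall's lemma, $y(r)\le Cr^{1/4}$ if $\e_0$ is small. Then $\|\eta(\rho)\|^2_{L^\infty}\le C\rho^{-1/2}$, and a second application shows that $y$ is bounded.

Let $\Theta(r)=\sup\{|\theta(u,\rho)|\mid u\in\R,\ \rho\ge r\}$. By \eqref{eq:hr}, $r|\partial_rk|\le2\Theta(r)+Cr^{-1/2}$. Also $r^2\partial_{rr}\eta=r\partial_rk-2\theta$. Taylor's formula on $[r,5r/4]$ thus yields $\Theta(r)\le Cr^{-1/2}+\Theta(r)/2$. Estimate \eqref{eq:decay} follows, the bound on $\partial_uk$ being given by the equation.

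\medskip
\emph{Step 2: Truncation.} Let $\chi$ be smooth, even and non-increasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $L\ge2$ let $\chi_L=\chi(\cdot/L)$, and
\[ w_L(u,r):=\chi_L(u)\Big(v(u,1)+\int_1^r\chi_L(\rho)k(u,\rho)\,d\rho\Big),\qquad\Sigma_L:=\q Lw_L-\chi_L(u)\frac Nr . \]
Lemma \ref{lem:flux} applies to $w_L$. In the rest of the proof, a cut-off written without argument is a function of $u$.

For $r\le L$ we have $w_L=\chi_Lv$ and $\Sigma_L=-2\chi_L'k$. So \eqref{eq:decay} gives
\[ \|\Sigma_L\|_{L^2}\le CL^{-1/2}r^{-1/2},\quad\|\partial_u\Sigma_L\|_{L^2}\le CL^{-1/2}r^{-3/2},\quad r^{1/2}\|\Sigma_L\|_{\dot H^{1/2}}\le C(Lr)^{-1/2}. \]
For $r\ge L$, \eqref{eq:decay} and \eqref{eq:flux} give $|w_L|+\|\partial_uw_L\|_{L^2}\le CL^{1/2}$. Also
\[ \q Lw_L=\big(\chi_L(u)\chi_L'(r)-2\chi_L'(u)\chi_L(r)\big)k-\chi_L(u)\chi_L(r)\frac{\sin2\eta}r+\frac{2w_L}{r^2}, \]
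so that in this range
\[ \|\Sigma_L\|_{L^2}\le CLr^{-2},\qquad\|\partial_u\Sigma_L\|_{L^2}\le Cr^{-3/2}. \]
We integrate these bounds in $r$, and use \eqref{eq:J}. For $1\le r\le L$, the function $\q B_L:=\q B[\Sigma_L]$ satisfies
\begin{equation}\label{eq:B}
\begin{gathered}
\|\q B_L(r)\|_{L^2_\omega}\le C,\qquad\|\omega\q B_L(r)\|_{L^2_\omega}\le CL^{-1/2},\\
\|\q B_L(r)-\q B_L(1)\|_{L^2_\omega}\le C\sqrt{r/L}.
\end{gathered}
\end{equation}
For $r\ge L$, the function $w_L-\chi_Lv$ is $O(\sqrt r)$, and its $u$ derivative is $O(\sqrt r/L)$. Hence
\begin{equation}\label{eq:far}
X[w_L](r)\le C\sqrt r,\qquad r^{-1/2}\|w_L-\chi_Lv\|_{\dot H^{1/2}}\le C\qquad\text{for }r\ge L .
\end{equation}

\medskip
\emph{Step 3: The main inequality.} Consider a finite convex combination
\[ (\zeta,w,\q B_\zeta)=\sum_jc_j(\chi_{L_j},w_{L_j},\q B_{L_j}),\qquad\text{where all }L_j\ge L . \]
Then $\q B[\q Lw]=\q B[\zeta N/r]+\q B_\zeta$. Estimating differences pointwise, we have
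\[ \|\zeta N\|_{\dot H^{1/2}}\le C\|\eta\|_{L^\infty}^2\|\zeta\eta\|_{\dot H^{1/2}}+C\|\eta\|_{L^\infty}^3\|\zeta\|_{\dot H^{1/2}} . \]
We combine this with \eqref{eq:J}, \eqref{eq:decay}, \eqref{eq:far} and Lemma \ref{lem:flux}. For $1\le r\le L$, we get
\begin{multline}\label{eq:main}
X[w](r)\le\max(\Phi[w](r),0)^{1/2}+\|\q B_\zeta(r)\|_{L^2_\omega}\\
+C\big(\|\zeta\|_{\dot H^{1/2}}+1/L\big)+C_1\int_r^\infty X[w](\rho)\frac{d\rho}{\rho^2}.
\end{multline}
In this range $w=\zeta v$. As $k=\theta+v/r$, integration by parts gives
\[ \Phi[w]=\int\zeta^2\big((\partial_uv)^2-\theta\,\partial_uv\big)du-\int\zeta\zeta'v\theta\,du-\int\zeta\zeta''v^2du . \]
By (T3), the first term is at most $\int(\zeta^2)'E\,du$. With $\tilde E:=E-v\theta/2$, we conclude that
\begin{equation}\label{eq:Phi}
\Phi[w](r)\le\int(\zeta^2)'\tilde E(u,r)\,du+Cr/L,\qquad\text{and}\qquad|\tilde E|\le Cr .
\end{equation}

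Fix $R=\max(1,4C_1)$, and take first $\zeta=\chi_L$. Its $\dot H^{1/2}$ norm does not depend on $L$. The number $K_L=\sup_{r\ge R}r^{-1/2}X[w_L](r)$ is finite, by \eqref{eq:flux} and \eqref{eq:far}. Estimates \eqref{eq:B}--\eqref{eq:Phi} give $K_L\le C+K_L/2$. Thus, uniformly in $L$,
\begin{equation}\label{eq:X}
X[w_L](r)\le C\sqrt r\qquad\text{for }r\ge R .
\end{equation}
By Fatou's lemma, $\|v(r)\|_{\dot H^{1/2}}<\infty$ for all $r\ge R$.

\medskip
\emph{Step 4: The energy is the same in the far past and in the far future.} Let $I_L=\{L\le|u|\le2L\}$. We claim that for each $r\ge R$,
\begin{equation}\label{eq:vmo}
\frac1{L^2}\iint_{I_L\times I_L}|\tilde E(u,r)-\tilde E(u',r)|\,dudu'\to0\quad\text{as }L\to\infty .
\end{equation}
Let $\Omega$ be the closure of the set of translates $\phi^u=\phi(u+\cdot,\cdot)$, for local uniform convergence. By Lemma \ref{lem:compact}, $\Omega$ is compact and $\tilde E(0,r)$ defines a continuous function on $\Omega$. The function
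\[ d(\phi_1,\phi_2)=\int_R^\infty\int_\R|\phi_1-\phi_2|^2(s,\rho)\,e^{-|s|-\rho}\,ds\,d\rho \]
is continuous on $\Omega\times\Omega$. By Lemma \ref{lem:unique}, it vanishes only on the diagonal. So for each $\delta>0$ there is $C_\delta$ such that
\[ |\tilde E(u,r)-\tilde E(u',r)|\le\delta+C_\delta\,d(\phi^u,\phi^{u'}). \]
Fix $s\in\R$ and $\rho\ge R$. The mean of $|v(u+s,\rho)-v(u'+s,\rho)|^2$ over $I_L\times I_L$ is at most a constant times a tail of the convergent integral defining $\|v(\rho)\|^2_{\dot H^{1/2}}$. Hence it tends to $0$. By dominated convergence, so does the mean of $d(\phi^u,\phi^{u'})$, and \eqref{eq:vmo} follows.

\medskip
\emph{Step 5: Conclusion.} As $L\to\infty$, the pair $(|\omega|^{1/2}\hat\chi_L,\q B_L(1))$ tends weakly to $0$ in $L^2_\omega\times L^2_\omega$, by scaling and by \eqref{eq:B}. Mazur's lemma provides convex combinations $(\zeta_n,w^n,\q B_{\zeta_n})$ as in Step 3, with all $L_j\ge n$, such that
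\[ \|\zeta_n\|_{\dot H^{1/2}}+\|\q B_{\zeta_n}(1)\|_{L^2_\omega}\to0 . \]
Fix $r\ge R$. By \eqref{eq:B}, $\q B_{\zeta_n}(r)\to0$ in $L^2_\omega$ as well. Next, $(\zeta_n^2)'=2\sum_jc_j\zeta_n\chi_{L_j}'$. Each function $\zeta_n\chi_{L_j}'$ is odd, supported in $I_{L_j}$, and bounded by $C/L_j$. So we may subtract from $\tilde E$ its mean over $I_{L_j}$ in the corresponding integral. Then \eqref{eq:Phi} and \eqref{eq:vmo} show that $\limsup_n\Phi[w^n](r)\le0$.

Let $Y(r)=\limsup_nX[w^n](r)$. By \eqref{eq:X} and convexity, $X[w^n](r)\le C\sqrt r$. We may therefore pass to the upper limit in \eqref{eq:main}:
\[ Y(r)\le C_1\int_r^\infty Y(\rho)\frac{d\rho}{\rho^2}\qquad\text{for }r\ge R . \]
By the choice of $R$, the finite number $\sup_{r\ge R}r^{-1/2}Y(r)$ is at most half of itself. So $Y=0$. As $\zeta_n=1$ on $[-n,n]$, this means that $\partial_uv=0$ for $r\ge R$. By Lemma \ref{lem:unique}, $\phi$ coincides with all its translates in $u$.
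\end{proof}

\section{Bubbling for a sequence of wave maps}

We now describe what can happen near the axis when a sequence of solutions is close to a constant away from it.

\begin{prop}\label{prop:core}
Let $\ell\in\q V\cup\q E$ and $0<\e\le\e_0$. Let $\phi_n$ be tame solutions on $[-2,2]\times(0,1]$, and set
\[ \mu_n(u):=\sup\{r\in(0,1]\mid|\phi_n(u,r)-\ell|\ge\e\},\qquad\sup\varnothing:=0 . \]
Assume that $\sup_u\mu_n(u)\to0$.
\begin{enumerate}
\item If $\ell\in\q V$, then $\mu_n=0$ on $[-1,1]$ for large $n$.
\item If $\ell\in\q E$ and $\phi_n(u,0^+)=0$ for all $u$, then $\ell=\iota\pi/2$ with $\iota\in\{-1,1\}$. Up to a subsequence, there exist $u_n\to0$ and $\lambda_n\to0$ such that
\[ \limsup_{n\to\infty}\ \sup_{0<r\le1}|\phi_n(u_n-r,r)-\iota Q(r/\lambda_n)|\le\e . \]
\end{enumerate}
\end{prop}

\begin{proof}
We start with a selection of points, in the spirit of the doubling lemma of \cite{PQS}. Suppose that $\mu_n(a_n)>0$ for some $a_n\in[-1,1]$, along a subsequence. Let $\delta_n=(\sup\mu_n)^{1/2}$. As $\mu_n$ is upper semicontinuous, $\mu_n(u)-\delta_n|u-a_n|$ reaches its maximum at some $u_n$. Then $\nu_n:=\mu_n(u_n)$ is positive, $|u_n-a_n|\le\delta_n$, and
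\begin{equation}\label{eq:select}
\mu_n(u)\le\nu_n+\delta_n|u-u_n|\qquad\text{for all }u\in[-2,2].
\end{equation}
By Lemma \ref{lem:compact}, a subsequence of $\tilde\phi_n(u,r):=\phi_n(u_n+\nu_nu,\nu_nr)$ converges to a tame solution $\tilde\phi$ on $\q H$. By construction,
\[ |\tilde\phi(0,1)-\ell|=\e,\qquad\text{and}\qquad|\tilde\phi-\ell|\le\e\quad\text{for }r\ge1 . \]
If $\ell\in\q V$, this contradicts Proposition \ref{prop:pole}. This proves (1).

In case (2), $\mu_n(0)>0$, so we can take $a_n=0$. By Proposition \ref{prop:equator} and Lemma \ref{lem:ode}(1), $\tilde\phi=m+\iota Q(\cdot/\lambda)$, where $m\in\q V$ and $\ell=m+\iota\pi/2$. Let $0<\e'\le\e_0$, and choose $c>0$ such that $|Q(r/\lambda)|<\e'$ for $r\le c$. For any $b\in\R$, part (1) applies to $\tilde\phi_n(b+cu,cr)$, with $(m,\e')$ in place of $(\ell,\e)$. It follows that $\tilde\phi_n\to\tilde\phi$ uniformly on bounded subsets of $\q H$. In particular $m=0$.

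Set $\lambda_n=\lambda\nu_n$, and let $K\ge2$. We have just shown that $\phi_n(u_n-r,r)-\iota Q(r/\lambda_n)\to0$ uniformly for $r\le K\nu_n$. For $K\nu_n\le r\le1$ and large $n$, \eqref{eq:select} gives $\mu_n(u_n-r)<r$. So in this range the difference is at most $\e+\sup_{s\ge K/\lambda}|Q(s)-\pi/2|$. It remains to let $K\to\infty$.
\end{proof}

\begin{cor}\label{cor:uniform}
Let $\phi_n$ be tame solutions on $\q K_{-2}$ which converge locally uniformly to $F(2r/|u|)$. Assume that $F$ has a limit $m\in\q V$ at $0$. Then $\phi_n(-1,r)\to F(2r)$ uniformly on $(0,1/2]$.
\end{cor}

\begin{proof}
Given $0<\e\le\e_0$, choose $c\le1/4$ such that $|F-m|<\e$ on $(0,4c]$. We apply Proposition \ref{prop:core}(1) to $\phi_n(cu-1,cr)$. For large $n$, we get $|\phi_n(-1,r)-m|<\e$ on $(0,c]$.
\end{proof}

The next lemma turns smallness of the angle into a bound on all first derivatives.

\begin{lem}\label{lem:lip}
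Let $\phi$ be a bounded tame solution on $\q K_a$, smooth up to $r=0$, with $\phi(u,0)=0$. There is a constant $C_\phi$ with the following property. If $a<b<0$, $0<r_0\le|a|$, and $|\phi|\le\e_0$ on $\q K_a\cap\{u\le b,\ r\le r_0\}$, then
\[ |\phi|/r+|\partial_r\phi|+|\partial_u\phi|\le C_\phi/r_0\qquad\text{on }\q K_a\cap\{u\le b\}. \]
\end{lem}

\begin{proof}
We work in $\q K_a\cap\{u\le b\}$. Let $M(r)=\sup_u|\phi(u,r)|$. By smoothness, $K:=\sup_{r\le r_0}(r_0/r)^{2/3}M(r)$ is finite. We integrate \eqref{eq:g} along rays, back to $u=a$. For $r\le r_0$,
\begin{equation}\label{eq:gbound}
|g(u,r)|\le\frac{C_\phi}{r_0}+C\int_r^{r_0}M(\rho)^2\frac{d\rho}{\rho^2},
\end{equation}
where $C$ is absolute. Since $M(\rho)^2\le\e_0K(\rho/r_0)^{2/3}$, we get $r|g|\le(C_\phi+C\e_0K)(r/r_0)^{2/3}$. Then \eqref{eq:ginv} yields $K\le C_\phi+C\e_0K$, so $K\le C_\phi$ if $\e_0$ is small.

Now $M(\rho)^2\le C_\phi(\rho/r_0)^{4/3}$, and \eqref{eq:gbound} improves to $|g|\le C_\phi/r_0$. This bound also holds for $r\ge r_0$, by (T2). We conclude with \eqref{eq:ginv} and the identities
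\begin{equation}\label{eq:deriv}
\partial_r\phi=\frac{h-\phi}r,\qquad\partial_u\phi=\frac1{2r}\int_0^r\Big(g-\frac{2h+\sin2\phi}\rho\Big)d\rho,
\end{equation}
the second of which follows from \eqref{eq:h}.
\end{proof}

\section{Rigidity from the light cone}

\begin{prop}\label{prop:cone}
Let $\phi$ be tame on $\q K$, and equal to a constant $\ell$ on the light cone. Then $\ell\in\q V\cup\q E$, and $\phi=F(2r/|u|)$ for a solution $F\in\q C^1((0,1])$ of \eqref{eq:ode} with $xF'$ bounded. If $\ell\in\q V$, then $\phi\equiv\ell$.
\end{prop}

\begin{proof}
On the light cone, $h=\ell+\theta$ is bounded and $dh/dr=\sin(2\ell)/r$. So $\sin2\ell=0$, and $h$ is constant there.

Let $\lambda>0$ and $\tilde\phi(u,r)=\phi(\lambda u,\lambda r)$. Then $\phi=\tilde\phi$ and $h=\tilde h$ on the light cone. Call $|u|/2-r$ the depth of the point $(u,r)$. It is constant along rays. At depth $z$, (T2) gives $|h-\tilde h|\le36z/r$. In particular $h-\tilde h\to0$ at infinity along each ray.

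Fix $r_0>0$, and let $N(z)$ be the supremum of $|h-\tilde h|$ over the points with $r\ge r_0$ and depth at most $z$. It is finite. At such a point, integration in $r$ from the light cone gives $r|\phi-\tilde\phi|\le\int_0^zN$. Integration along rays then gives
\[ N(z)\le\frac2{r_0}\int_0^zN(z')\,dz' . \]
So $N=0$ and $\phi=\tilde\phi$. As $\lambda$ is arbitrary, $\phi$ is self-similar. The last statement follows from Lemma \ref{lem:ode}(2).
\end{proof}

\section{Proof of the main theorems}

Let $\psi$ be a smooth singular solution on $\Gamma$, and let $\phi_\lambda(u,r)=\phi(\lambda u,\lambda r)$. By Proposition \ref{prop:bound}, the $\phi_\lambda$ are tame on domains which exhaust $\q K$ as $\lambda\to0$. The three cases of Theorem \ref{th1} clearly exclude each other.

\subsection{Convergent trace}

Assume that $q(t)\to\ell\in\R$. By Lemma \ref{lem:compact} and Proposition \ref{prop:cone}, $\ell\in\q V\cup\q E$, and every sequence $\phi_{\lambda_n}$ with $\lambda_n\to0$ has a subsequence which converges to a self-similar solution.

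\medskip
\emph{Step 1: $\ell\in\q E$.} Otherwise $\phi_\lambda\to\ell$ locally uniformly on $\q K$. By Corollary \ref{cor:uniform}, $\sup_r|\phi(u,r)-\ell|\to0$ as $u\to0$. So $\ell=0$, and $|\phi|\le\e_0$ on some $\q K_a$. Lemma \ref{lem:lip}, with $r_0=|a|$, shows that $\psi$ is not singular. This is a contradiction.

\medskip
\emph{Step 2: Uniqueness of the limit.} Each limit has the form $F_p(2r/|u|)$ with $p\in\q P$, and $p$ is the limit of $\theta(-\lambda_n,\lambda_n/2)$. The function $\lambda\mapsto\theta(-\lambda,\lambda/2)$ is bounded and continuous, so its limit points at $0$ form an interval. This interval lies in the countable set $\q P$, and is thus a single point $p$. Therefore $\phi_\lambda\to F_p(2r/|u|)$ as $\lambda\to0$, in the sense of Lemma \ref{lem:compact}.

\medskip
\emph{Step 3: The case $p\ne0$.} By Lemma \ref{lem:ode}(2) and Corollary \ref{cor:uniform}, $\phi(u,x|u|/2)\to F_p(x)$ uniformly on $(0,1]$ as $u\to0$. Hence $F_p(0^+)=0$ and $\ell=\iota\pi/2$ with $\iota=\pm1$. Also $\phi$ is bounded, and $|\phi|\le\e_0$ on $\q K_a\cap\{r\le c|u|\}$ for some $a<0$ and $c\in(0,1)$. Lemma \ref{lem:lip}, with $b=-\lambda$ and $r_0=c\lambda$, gives
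\[ |\phi_\lambda|\le C_\phi\min(r,1)\qquad\text{for }a/\lambda\le u\le-1 . \]
Let $g_\lambda$ and $S_\lambda$ be associated with $\phi_\lambda$. For $-2\le u\le-1$, \eqref{eq:g} gives
\[ g_\lambda(u,r)=O(\lambda)+\int_0^{(u-a/\lambda)/2}\frac{S_\lambda(u-2\sigma,r+\sigma)}{(r+\sigma)^2}\,d\sigma . \]
The integrand is bounded by $C_\phi\min(1,\sigma^{-2})$, and $S_\lambda$ converges locally uniformly on $\q K$. So $g_\lambda$ converges uniformly on $\q K\cap\{-2\le u\le-1\}$. By \eqref{eq:ginv} and \eqref{eq:deriv}, $\phi_\lambda$ converges in $\q C^1$ on the closure of this set. This closure contains the slice $u+r=-1$, which corresponds to $t=T-\lambda$. We obtain case (1) of Theorem \ref{th1}, with $f(\rho)=\iota F_p(2\rho/(1+\rho))$.

\medskip
\emph{Step 4: The case $p=0$.} Now $F_p\equiv\ell$, so that $\psi(t,(T-t)\rho)\to\ell$ locally uniformly on $(0,1]$. As $\psi(t,0)=0$, this implies $(T-t)\|\partial_r\psi(t)\|_{L^\infty(r\le T-t)}\to\infty$.

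Let $0<\e\le\e_0$ and $\tau_n\to0^+$. Proposition \ref{prop:core}(2) applies to $\phi_{\tau_n}(u/4-1,r/4)$. It shows that $\ell=\iota\pi/2$. A line $u+r=\text{constant}$ is a time slice, so we also get times $t_n$ with $T-t_n\sim\tau_n$, and scales $\lambda_n\ll\tau_n$, such that
\[ \limsup_{n\to\infty}\ \sup_{r\le\tau_n/4}|\psi(t_n,r)-\iota Q(r/\lambda_n)|\le\e . \]
For $\tau_n/4\le r\le T-t_n$, both terms tend uniformly to $\ell$. A diagonal argument with $\e\to0$ gives case (2).

\subsection{Oscillating trace}

Assume that $\sin2q$ has a constant sign near $T$, zeros being allowed. By continuity, $q$ stays between two consecutive points of $\q V\cup\q E$. On the light cone, $h=q+\theta$ is then bounded, and it is monotone by \eqref{eq:h}. Hence
\[ \int^T|\sin2q(t)|\frac{dt}{T-t}<\infty . \]
By (T2) and \eqref{eq:flux}, $q$ is a uniformly continuous function of $\ln(T-t)$. So $\sin2q\to0$, and $q$ has a finite limit.

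Assume next that the oscillation of $q$ on $[T-2\tau,T-\tau]$ tends to $0$. Let $\lambda_n\to0$. After subtracting suitable elements of $\q V$, a subsequence of $\phi_{\lambda_n}$ converges to a tame solution which is constant on the light cone. By Proposition \ref{prop:cone}, this constant lies in $\q V\cup\q E$. So again $\sin2q\to0$, and $q$ has a finite limit.

Finally, let us check that $q$ cannot tend to $\pm\infty$ unless both properties in case (3) hold: this is contained in the two previous paragraphs, since each alternative assumption produces a finite limit. Thus, if $q$ has no limit in $\R$, we are in case (3), where ``limit'' is understood in this sense. Theorem \ref{th1} is proved. \qed

\subsection{The \texorpdfstring{$L^\infty$}{L-infinity} threshold}

We now prove Theorem \ref{th2}. If $\psi$ is singular and $0\le q\le\pi/2$ near $T$, then case (3) is excluded, and $q\to\pi/2$. This proves the second assertion of (1). If moreover $0\le\psi\le\pi/2$ on $\Gamma$, case (2) is also excluded, because $\sup Q>\pi/2$. So case (1) holds, with a profile taking values in $[0,\pi/2]$. Lemma \ref{lem:ode}(4) gives (2).

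Suppose that no $\delta_0$ is suitable. Then there exist singular solutions $\phi^n$ whose traces are eventually within $1/n$ of some $\ell_n\in\q V$. The bound $|\phi^n-\ell_n|\le\e_0$ cannot hold on any $\q K_a$: it would force $\ell_n=0$, and Lemma \ref{lem:lip} would apply. So we can choose $\lambda_n$ so small that $\phi_n:=\phi^n_{\lambda_n}-\ell_n$ is tame on $\q K_{-n}$, has trace bounded by $1/n$ there, and satisfies $\sup_r|\phi_n(-1,r)|>\e_0$. By Lemma \ref{lem:compact} and Proposition \ref{prop:cone}, $\phi_n\to0$ locally uniformly on $\q K$. This contradicts Corollary \ref{cor:uniform}. \qed

\appendix

\section{Proof of Lemma \ref{lem:ode}}

\emph{Proof of (1) and (2).} Both equations read $(x^2F')'=\sin2F/(1-\kappa x)$, with $\kappa=0$ or $\kappa=1$. Let $\theta=xF'$, and let a dot denote the derivative in $\ln x$. Then
\begin{equation}\label{eq:system}
\dot F=\theta,\qquad\dot\theta=\frac{\sin2F}{1-\kappa x}-\theta,\qquad\dot x=x .
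\end{equation}
As in \cite{Biz}, we use the monotone quantity
\[ W=\tfrac12(1-\kappa x)\theta^2-\sin^2F,\qquad\dot W=-(1-\kappa x/2)\theta^2 . \]
If $\theta$ is bounded, so is $W$, and $\int\theta^2dx/x<\infty$. Since $\dot\theta$ and $\ddot\theta$ are bounded near $x=0$, both $\theta$ and $\dot\theta$ tend to $0$ there. So $F$ has a limit $m\in\q V\cup\q E$ at $0$. When $\kappa=0$, it likewise has a limit $\ell\in\q V\cup\q E$ at infinity. When $\kappa=1$, set $\ell=F(1)$.

If $F$ is not constant, $W$ decreases strictly from $-\sin^2m$ to $-\sin^2\ell$. Hence $m\in\q V$ and $\ell\in\q E$. Also $W<0$, so $F$ does not meet $\q V$, and $\ell=m\pm\pi/2$. When $\kappa=0$, the point $(F,\theta)=(m,0)$ is a saddle with eigenvalues $1$ and $-2$. Its two unstable orbits are $m\pm Q(\cdot/\lambda)$. The point $(\pi/2,0)$ is a focus, which shows that $\sup Q>\pi/2$.

\medskip
\emph{Proof of (3).} Write $F=\ell+(1-x)Z$. The problem is equivalent to
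\[ Z(x)=-\frac px-\int_x^1\frac{y-x}{xy(1-x)}\,\frac{\sin(2(1-y)Z(y))}{1-y}\,dy . \]
The kernel of this Volterra equation is bounded by $x^{-2}$. The nonlinearity is entire in $Z$, locally uniformly in $y\in(0,1]$, and is $2$-Lipschitz on $\R$. So there is a unique solution, and it is real analytic in $p$.

By the above, $p\in\q P$ if and only if $W\le0$ on $(0,1]$. Hence $\q P$ is closed. It is also bounded. Indeed $|Z|\le C|p|$ on $[1/2,1]$ by Gronwall's lemma, so that $|Z(1/2)+2p|\le C\ln(2+|p|)$, whereas $|Z(1/2)|\le\pi$ if $p\in\q P$.

Let $p_0\in\q P\setminus\{0\}$. As $x\to0$, the corresponding orbit of \eqref{eq:system} tends to an equilibrium $(m,0,0)$ with eigenvalues $1,1,-2$. Its local unstable manifold is an analytic surface. Let $\delta>0$ be small, and choose $x_1$ small, such that this orbit is close to $(m,0,0)$ at $x_1$ and $W(x_1)>-\delta$.

If $p\in\q P$ is close to $p_0$, then $-\delta\le W\le0$ on $(0,x_1]$. On this interval $\dot\theta$ is bounded by an absolute constant, $\int\theta^2dx/x\le2\delta$, and $\sin^2F\le\theta^2/2+\delta$. So the orbit stays close to $(m,0,0)$ for all $x\le x_1$, and therefore lies on the local unstable manifold. Conversely, an orbit on this manifold has bounded $\theta$. Thus, near $p_0$, $\q P$ is the zero set of an analytic function.

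It follows that the accumulation points of $\q P$ form an open and closed subset of $\R\setminus\{0\}$. This subset is bounded, hence empty, and $\q P$ is countable.

\medskip
\emph{Proof of (4).} We use the classical uniqueness argument for sublinear equations (see \cite{BO}). Let $f_1,f_2$ be two such profiles, and $z_i=\pi/2-f_i$. By uniqueness for the ODE, $z_i>0$ on $[0,1)$. Suppose that $z_1>z_2$ on a maximal interval $(\alpha,\beta)$. Then $z_1=z_2$ at both endpoints, so $D=\rho^2(z_1'z_2-z_1z_2')$ satisfies $D(\alpha)\ge0\ge D(\beta)$. But on $(\alpha,\beta)$,
\[ D'=\frac{z_1z_2}{1-\rho^2}\Big(\frac{\sin2z_2}{z_2}-\frac{\sin2z_1}{z_1}\Big)>0, \]
because $\sin(2z)/z$ decreases strictly on $(0,\pi/2]$. This is a contradiction, and by symmetry $f_1=f_2$. \qed

\end{document}
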